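# The growth exponent of optimal paths and the dimension of Minimal Spanning Tree branches in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** Give the sites of the triangular lattice independent uniform labels. Join two sites at distance $n$ by the path whose largest label is smallest, breaking ties by the second largest, and so on. We prove that this optimal path has length $n^{d+o(1)}$ for a deterministic $d$, and that its length is tight on its natural scale. The same $d$ is almost surely the Hausdorff dimension of the branch joining two given points in the scaling limit of the Minimal Spanning Tree.

The main step is a quasi-multiplicativity theorem for optimal paths. Optimality involves all percolation levels at once, and we use the count of pivotal sites to bring a path down to a single level, where it can be separated and glued.

**Contents.** 1. Introduction. 2. Levels, arms and paths. 3. Separation argument. 4. Gluing two scales. 5. Length and dimension. A. Appendix: Optimal paths follow the tree.

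## 1 Introduction

One random fractal curve appears in the physics of disordered media under three names:

1) **optimal paths in strong disorder**: geodesics for weights so spread out that the largest term dominates every sum [CMB94, NS94];

2) **watersheds**: the lines between drainage basins in an uncorrelated landscape [SAAH12];

3) **branches of the Minimal Spanning Tree**, or backbones of invasion percolation [ABNW99].

In the plane, simulations give all three a dimension close to $1.22$. This paper proves that such an exponent exists.

### 1.1 Optimal paths and the Minimal Spanning Tree

Let $(U_x)$ be independent uniform $[0,1]$ labels on the sites of the triangular lattice $\mathbb T$. Call a finite set of sites **cheaper** than another if its sum $\sum_x e^{\beta U_x}$ is smaller for all large $\beta$. Equivalently, the largest label in their symmetric difference belongs to the other set. A path is **optimal** in $G\subseteq\mathbb T$ if it is the cheapest path in $G$ between its ends. Let $\pi_n$ be the optimal path in $\mathbb T$ from $0$ to $n$, and $|\pi_n|$ its number of sites.

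Order the edges lexicographically by $(\max(U_x,U_y),\min(U_x,U_y))$. Garban, Pete and Schramm [GPS18b] proved that the Minimal Spanning Tree for this order has a scaling limit $\mathsf{MST}_\infty$, invariant under translations, rotations and scalings. On the lattice, its paths differ microscopically from optimal paths. The Appendix shows that the difference disappears in the limit.

### 1.2 The question of the growth exponent

Aizenman, Burchard, Newman and Wilson [ABNW99] showed that the branches of subsequential limits of the tree have dimensions in a compact subinterval of $(1,2)$. The upper bound was lowered to below $7/4$ in [GPS18b], where the dimension is left as an open problem. To our knowledge, neither the existence of a growth exponent nor the existence of a common dimension for the branches was known.

For three-dimensional loop-erased random walk, the corresponding problem was solved by Shiraishi [Sh18], building on Kozma's scaling limit [Ko07]. The scaling limit of the intrinsic metric of critical planar clusters, which concerns a different path, is the subject of [DMMY26].

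A scaling limit does not settle the question by itself. It counts the mesoscopic boxes that a path visits, and forgets how long the path is inside them. The path also chooses its boxes, so they need not be typical.

### 1.3 The main results and techniques

**Theorem 1.1 (Growth exponent).** *There are $d\in[1,2]$ and numbers $L(n)=n^{d+o(1)}$ such that $|\pi_n|/L(n)$ is tight in $(0,\infty)$. In particular, $\log|\pi_n|/\log n\to d$ in probability.*

**Theorem 1.2 (Dimension of branches).** *Fix distinct $u,v\in\mathbb C$. Almost surely, every path of $\mathsf{MST}_\infty$ from $u$ to $v$ has Hausdorff dimension $d$.*

Let $B_r$ be the ball of radius $r$ around the origin. Let $\mathcal E(s,r)$ be the event that some path optimal in $B_r$, with both ends on $\partial B_r$, meets $B_s$. Write $e(s,r)$ for its probability, with $e(s,r)=1$ if $s\ge r$. We take $L(n)=n^2e(0,n)$.

**Theorem 1.3 (Quasi-multiplicativity).** *Uniformly in $0\le s\le r\le n$,*
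$$e(s,n)\asymp e(s,r)\,e(r,n).$$
*Moreover, uniformly in integers $m\ge1$, all limit points of $e(r,mr)$ as $r\to\infty$ are comparable to $m^{d-2}$.*

The starting point is the idea behind the pivotal measure of [GPS13]. A rare arm event is cut at an intermediate scale, and once its arms are **separated**, the two sides nearly forget each other. The number of special sites is then governed by the number of special boxes, which the scaling limit can see. We prove a version of this, up to constants, for optimal paths.

The obstacle is that $\mathcal E(s,r)$ is not an event of any single percolation configuration. We get around it in three steps.

First, lowering the labels on an optimal path keeps it optimal. The cost of making the path open at a subcritical level is controlled by the **normalized number of pivotal sites**, with the normalization of [GPS13]. After this, the path is an isolated wire in a subcritical environment.

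Second, we splice such a wire into a much longer optimal path, behind a **wall** that protects the rest of that path. This gives the first part of Theorem 1.3, and the scaling limit then yields the exponent.

Third, splicing at many possible places shows that a short path is unlikely, as in Kesten's pattern theorem [Ke63].

We do not determine the value of $d$, and we do not prove that $|\pi_n|/L(n)$ converges.

## 2 Levels, arms and paths

### 2.1 Notation and basics

Distances are graph distances, $B_r(z)$ is a ball, and $\partial B_r(z)$ is its outer layer. We ignore the rounding of radii, and put $\bar s=\max(s,1)$. A site is **$p$-open** if its label is at most $p$, and **$p$-closed** otherwise.

Let $\alpha_j(s,t)$ be the critical probability of $j$ alternating arms across $B_t\setminus B_s$, and $\alpha_j(t)=\alpha_j(0,t)$. Given a large scale $r$, set
$$w=\frac1{r^2\alpha_4(r)},\qquad p_K=\tfrac12+Kw.$$
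The **$K$-window** consists of the sites with labels in $(p_{-K},p_K]$. Color the sites below the window open and those above it closed. Let $\mathcal A_K(z,s,t)$ be the event that some coloring of the window produces four alternating arms across $B_t(z)\setminus B_s(z)$.

We use the following known facts.

**(F1)** For fixed $K$, the Russo–Seymour–Welsh (RSW) estimates hold for $p\in[p_{-K},p_K]$ at all scales up to any fixed multiple of $r$ [Ke87, No08].

**(F2)** Fix $\epsilon$ and $A$. The probability that $B_{Ar}$ contains a $p_{-K}$-open or a $p_K$-closed path of diameter $\epsilon r$ tends to $0$ as $r\to\infty$ and then $K\to\infty$. A $p_1$-closed path crosses $B_{mr}\setminus B_{8r}$ with probability at most $Ce^{-cm}$ [Ke87, No08].

**(F3)** For $s\le t\le r$, we have $\mathbf P[\mathcal A_K(z,s,t)]\le C_K\alpha_4(s,t)$. This is the stability lemma of [GPS18a, Section 8]; see also [DSV09].

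**(F4)** The probabilities $\alpha_4$ are quasi-multiplicative, $\alpha_4(s,t)\le C(\bar s/t)^{9/8}$, $w\to0$ as $r\to\infty$, and $\alpha_6(t)/\alpha_4(t)\to0$ as $t\to\infty$ [Ke87, SW01].

Covering a sphere by $O(1/\rho)$ small balls, (F3) and (F4) give, for $R\le4r$ and $\rho r\ge1$,
$$\mathbf P\big[\mathcal A_K(z,\rho r,r/8)\text{ for some }z\in\partial B_R\big]\le C_K\,\rho^{1/8}.\tag{2.1}$$

We also use **monotone surgery**. Let $W$ be an increasing event depending on a deterministic finite set $T$. By the Harris inequality and Strassen's theorem [St65], one can raise the labels in $T$, using extra randomness, so that the result has law $\mathbf P[\,\cdot\mid W]$. An event that holds after the surgery with probability $q$ therefore has probability at least $q\,\mathbf P[W]$. For decreasing $W$, one lowers labels instead. For successive surgeries, the factors $\mathbf P[W]$ multiply.

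### 2.2 Optimal paths

Subpaths of optimal paths are optimal. We often use the following consequence:

**(M)** If two sites of an optimal path can be joined by a path with $p$-open interior, then the part of the optimal path between them has $p$-open interior.

Suppose that a $\frac12$-open circuit surrounds $0$ and $n$, and a $\frac12$-closed circuit surrounds it. A path that reaches the closed circuit can be made cheaper by a shortcut along the open one. So $\pi_n$ exists, and by RSW, $\operatorname{diam}(\pi_n)/n$ is tight.

Let $k$ be an interior site of a path $P$. A **bypass** of $k$ is a path in $G\setminus P$ that is adjacent to both halves of $P\setminus\{k\}$.

**Lemma 2.1.** *A self-avoiding path $P$ is optimal in $G$ if and only if it has no chords and, for each interior site $k$, every bypass of $k$ contains a label larger than $U_k$. In particular, optimality is preserved by raising labels off $P$ and by lowering labels on $P$.*

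**Proof.** A chord, or a bypass with smaller labels, gives a cheaper path. Conversely, let $P'$ be a competitor that does not contain all of $P$, and let $k$ have the largest label in $P\setminus P'$. Then $P'$ contains a bypass of $k$, and hence a site off $P$ with a larger label. ∎

**Lemma 2.2.** *Let $P$ be optimal in $G$, and let $k$ be an interior site with $U_k>p$. Color $P\setminus\{k\}$ and the $p$-open sites open, and all other sites closed. Then the two halves of $P\setminus\{k\}$ lie in different open clusters of $G$. Consequently:*

*(i) If $G=B_r$ and the ends of $P$ lie on $\partial B_r$, then a $p$-closed path joins $k$ to $\partial B_r$.*

*(ii) Suppose that $p=p_{-K}$, that $B_t(z)\subseteq G$, and that $P$ is $p_K$-open in $B_t(z)$. If both halves cross $B_t(z)\setminus B_s(z)$, then $\mathcal A_K(z,s,t)$ occurs.*

**Proof.** An open path between the halves would contain a $p$-open bypass of $k$. For (i), duality gives a closed path that has its ends on $\partial B_r$ and separates the ends of $P$. It can cross $P$ only at $k$. For (ii), the coloring is admissible in the ball, and two open crossings in different clusters give four alternating arms. ∎

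### 2.3 First bounds on hitting probabilities

The function $e(s,r)$ increases in $s$ and decreases in $r$. The path $\pi_{4r}$ meets $\partial B_{2r}$, which can be covered by $O(r/\bar s)$ balls of radius $s$. Similarly, $B_t$ can be covered by $O((t/\bar s)^2)$ such balls. Therefore
$$e(s,r)\ge c\,\bar s/r\quad(r\ge\bar s),\qquad e(t,n)\le C(t/\bar s)^2\,e(s,n-t)\quad(t\ge\bar s).\tag{2.2}$$

Now contract $B_r$ to one vertex with label $0$. Let $\mathcal B(r,n)$ be the event that, in the contracted $B_n$, the optimal path between some two boundary sites uses this vertex. Write $b(r,n)$ for its probability, with $b(r,n)=1$ if $r\ge n$.

This event does not depend on the labels in $B_r$. Contraction only makes the paths that meet $B_r$ cheaper, so $\mathcal B(r,n)$ contains $\mathcal E(r,n)$ and increases with $r$. Hence
$$e(s,n)\le e(s,r)\,b(r,n).\tag{2.3}$$

## 3 Separation argument

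Fix a scale $r$ and parameters $\delta,\epsilon,K$. Call a site **low** if it is $p_{-K}$-open, and **high** otherwise.

**Definition 3.1.** A **channel** through a site $o\in B_{r/8}$ is a path $Q\subseteq B_{r/2}$, split by $o$ into halves $Q_\pm$ that end at sites $x_\pm\in\partial B_{r/2}$, such that:

- **(C1)** $Q$ is low, and is optimal in $B_r$;
- **(C2)** $\operatorname{dist}(x_\pm,Q_\mp)\ge\delta r$;
- **(C3)** $B_r\setminus(B_{r/4}\cup Q)$ contains no low path of diameter $\epsilon r$.

Divide $\partial B_{r/2}$ into $O(1/\delta)$ arcs of diameter at most $\delta r/100$. The **type** $\tau=(\tau_-,\tau_+)$ of a channel is the pair of arcs containing its ends. Let $F_\tau$ be the set of sites $o\in B_{r/8}$ through which there is a channel of type $\tau$.

Call a radius $R$ **$D$-regular** for $s$ if
$$e(s,t)\le D\,(R/t)^{3/2}\,e(s,R)\qquad\text{for all }1\le t\le R.$$
We will see in Section 4.3 that all radii are regular.

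**Proposition 3.2 (Separation).** *For every $D$ there is $\delta>0$ with the following property. For every $\epsilon>0$ and all sufficiently large $K$, there are $c>0$ and $r_0$ such that, if $r\ge r_0$, $s\le r/16$ and $2r$ is $D$-regular for $s$, then*
$$\sum_\tau\mathbf P\big[F_\tau\cap B_s(x)\ne\emptyset\big]\ge c\,e(s,2r)\qquad\text{for all }x\in B_{r/16}.$$

**Proof.** Let $\mathcal E$ be the event that a path $P$, optimal in $B_r$ and with ends on $\partial B_r$, visits some $o\in B_s(x)$. Then $\mathbf P[\mathcal E]\ge e(s,2r)$. Choose $P$ and $o$ by any measurable rule. Let $Q$ be the part of $P$ around $o$, stopped in both directions on reaching $\partial B_{r/2}$.

*Discarding bad configurations.* The event $\mathcal E$ implies the translate of $\mathcal E(s,r/8)$ to $x$, which depends only on $B_{r/4}$. So every event $\mathcal N$ depending on the labels outside $B_{r/4}$ satisfies
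$$\mathbf P[\mathcal E\cap\mathcal N]\le64D\,e(s,2r)\,\mathbf P[\mathcal N].$$
Using (F2) and (2.1), choose first $K_0$, then $\delta$, and then $K\ge K_0$, so that each of the following has probability at most $1/(1000D)$:

1. a $p_{K_0}$-closed path crosses $B_r\setminus B_{3r/4}$, or a $p_{-K_0}$-open path crosses $B_{r/3}\setminus B_{r/4}$;
2. $\mathcal A_{K_0}(z,\delta r,r/8)$ occurs for some $z\in\partial B_{r/2}$;
3. $B_r\setminus B_{r/4}$ contains a low path of diameter $\epsilon r$.

Suppose that none of these occurs. Then (C3) holds, and $P$ is $p_{K_0}$-open in $B_{3r/4}$ by Lemma 2.2(i).

Condition (C2) holds too. If $Q_+$ came within $\delta r$ of $x_-$, the part of $P$ between the two visits would pass through $o$, and would therefore contain a $p_{-K_0}$-closed site. Lemma 2.2(ii) would then give the second bad event. It remains to make $Q$ low.

*Counting pivotal sites.* Let $\mathcal P$ be the set of $k\in B_{r/2}$ for which $\mathcal A_K(k,0,r/4)$ occurs. Suppose $|k-x|=t$. The event $\mathcal E\cap\{k\in\mathcal P\}$ implies three independent events:

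- the translate of $\mathcal E(s,t/2)$ to $x$;
- $\mathcal A_K(k,0,t/4)$;
- $\mathcal A_K(x,2t,r/8)$, when $2t<r/8$.

By (F3) and (F4), its probability is at most $C\alpha_4(r)\,e(s,t/2)$. Regularity now gives
$$\mathbf E\big[w|\mathcal P|\,;\mathcal E\big]\le Cr^{-2}\sum_{t\le r}t\,(r/t)^{3/2}\,e(s,2r)\le C'e(s,2r).$$
So there is a constant $M$ for which the following event $\mathcal E'$ has probability at least $e(s,2r)/2$: $\mathcal E$ occurs, no bad event occurs, and $w|\mathcal P|\le M$.

*Lowering the path.* On $\mathcal E'$, let $J$ be the set of high sites of $Q$. They all lie in the $K$-window. Replace their labels by arbitrary low labels. By Lemma 2.1, $Q$ becomes a channel.

This operation can only shrink $\mathcal P$, since it removes some freedom of coloring. On the other hand, every $k\in J$ still belongs to $\mathcal P$. Indeed, the coloring of Lemma 2.2 gives $k$ its four arms, and it already makes the other sites of $J$ open.

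Let $\mathcal G$ be the event that a channel passes through some site of $B_s(x)$. A given site lies in the window with probability $2Kw$, and is low with probability at least $1/3$. Summing over the possible sets $J$,
$$\mathbf P[\mathcal E']\le\sum_J(6Kw)^{|J|}\,\mathbf P\big[\mathcal G,\ J\subseteq\mathcal P,\ w|\mathcal P|\le M\big]\le e^{6KM}\,\mathbf P[\mathcal G].\qquad∎$$

We now explain how a channel is used. A **pair of tubes** for $\tau$ consists of two deterministic connected sets $T_\pm$, disjoint from $B_{r/3}$, such that:

- $T_-$ and $T_+$ are at distance at least $10\epsilon r$;
- $T_\pm$ contains the ball of radius $\delta r/10$ around the midpoint of $\tau_\pm$;
- every site of $T_\pm$ within $10\epsilon r$ of $B_{r/2}$ lies within $\delta r/2$ of $\tau_\pm$.

We always take $\epsilon\le\delta/100$. Then (C2) shows that $T_\pm$ is at distance at least $10\epsilon r$ from $Q_\mp$, for every channel $Q$ of type $\tau$.

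**Lemma 3.3 (Forcing).** *Let $Q$ be a channel of type $\tau$ through $o$ for labels $U$. Assume:*

**(S)** *every low path of diameter $\epsilon r$ that comes within $5\epsilon r$ of a tube meets $Q$.*

*Let $U'$ be obtained by lowering labels in the tubes. If a path is low and optimal in $\mathbb T$ for $U'$, and meets both tubes, then it contains $o$.*

**Proof.** Take a minimal subpath from $T_-$ to $T_+$. Its interior avoids the tubes, so it is low for $U$. By (S), its first interior site $q_-$ on $Q$ lies within $\epsilon r+1$ of $T_-$, so $q_-\in Q_-$. Similarly, its last interior site $q_+$ on $Q$ lies in $Q_+$.

By (C3), the part between $q_-$ and $q_+$ stays in $B_r$. If it differed from $Q[q_-,q_+]$, it would be more expensive for $U$. It would then be more expensive for $U'$, because its own labels have not changed. So it equals $Q[q_-,q_+]$, which contains $o$. ∎

## 4 Gluing two scales

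### 4.1 General setup and statement

Let $n=mr$. Let $Z$ be the set of $z\in r\mathbb T$ with $n/8\le|z|\le7n/8$. Say that $z$ is **hit** if $\pi_n$ meets $B_r(z)$. Let $X$ count the hit points with $n/4\le|z|\le3n/4$. Always $X\ge cm$.

Let $\mathcal H$ be a family of nonempty subsets of $B_{r/8}$, and $\mathcal Y$ a family of paths. Define
$$\mathcal I_z=\big\{\pi_n\supseteq z+H\text{ for some }H\in\mathcal H,\ \text{ and }\ \pi_n\setminus B_{8r}(z)\subseteq\gamma\text{ for some }\gamma\in\mathcal Y\big\}.$$

**Proposition 4.1 (Gluing).** *Given $\delta$, take $\epsilon$ small enough and then $K$ large enough. For all large $r$ and $m$, and all $\tau,\mathcal H,\mathcal Y$,*
$$\sum_{z\in Z}\mathbf P[\mathcal I_z]\ \ge\ c\,\mathbf P[F_\tau\in\mathcal H]\,\Big(\mathbf E[X;\pi_n\in\mathcal Y]-Ce^{-cm}\Big),$$
*where $c$ and $C$ depend only on $\delta,\epsilon,K$.*

In words, an independent channel can be installed at a typical place visited by the path, at constant cost and without creating new pieces of path far away. The danger is that the new low labels might attract a completely different route. We prevent this by first surrounding the place with a wall, which costs little because optimality is increasing in the labels off the path.

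### 4.2 Proof of the main estimate

**Step 1: nice places.** Call the origin **nice** if the following conditions hold, and define nice points $z$ by translation.

- **(N1)** No $p_{-K_1}$-open path crosses $B_{3r}\setminus B_{2r}$.
- **(N2)** $\mathcal A_{K_1}(y,\rho_1r,r/8)$ fails for all $y\in\partial B_{4r}$.
- **(N3)** $B_{8r}$ contains no low path of diameter $\epsilon r$.
- **(N4)** $\mathcal A_K(y,2\rho r,r/8)$ fails for all $y\in\partial B_{4r}$.

Choose $K_1\ge1$, $\rho_1$, $\epsilon$, $K\ge K_1$ and $\rho\le\epsilon$ in this order, with $\epsilon$ small in terms of $\delta$ and $\rho_1$. By (F2) and (2.1), the probability of not being nice can be made smaller than any given $\eta_0$.

Call points of $Z$ adjacent if they are within distance $3r$. Niceness has bounded range of dependence on this graph. So, in a given set of $j$ points, at least half fail to be nice with probability at most $2^j\eta_0^{\,c'j}$, for an absolute $c'>0$. There are at most $C^j$ connected sets of size $j$ through a given point.

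Fix $\eta_0$ small enough to beat this entropy. Every component of the hit set that contributes to $X$ has at least $cm$ points. A union bound gives
$$\sum_{z\in Z}\mathbf P[\pi_n\in\mathcal Y,\ z\text{ hit and nice}]\ge\tfrac12\mathbf E[X;\pi_n\in\mathcal Y]-Ce^{-cm}.\tag{4.1}$$

**Step 2: the wall.** Fix $z$ and translate it to the origin. Write $\gamma$ for the path $\pi_n$ before any surgery, and $u,v$ for its ends.

Let $\mathcal O$ be the event that a $p_1$-open circuit in $B_{n/9}$ surrounds $B_{8r}$. By (F2), $\mathbf P[\mathcal O^c]\le Ce^{-cm}$. On $\mathcal O$, property (M) shows that $\gamma$ is $p_1$-open in $B_{8r}$. The same is true of the optimal path after any change of labels inside $B_{8r}$.

Suppose that the origin is hit and nice, and that $\mathcal O$ holds. Let $y_-$ and $y_+$ be the first and last sites of $\gamma$ in $B_{4r}$. By (N1), there is a $p_{-K_1}$-closed site of $\gamma$ between them. Lemma 2.2(ii), with (N2) and (N4), gives:

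- **(P1)** $|y_--y_+|\ge\rho_1r$.
- **(P2)** For each sign, the sites of $\gamma$ in $B_{\rho r}(y_\pm)$ are low, and so are those between two visits of $\gamma$ to that ball.

These two properties depend only on $\gamma$ and its labels. Put
$$V=B_{4r-\rho r/4}\cup B_{\rho r/2}(y_-)\cup B_{\rho r/2}(y_+).$$
A **wall** is a circuit in $\big(B_{4r}\cup B_{\rho r}(y_-)\cup B_{\rho r}(y_+)\big)\setminus V$ that surrounds $V$, and whose sites off $\gamma$ are $p_1$-closed.

Condition on $\gamma$ and its labels. By Lemma 2.1, the remaining labels are independent uniforms conditioned on an increasing event. Both (N3) and the existence of a wall are increasing. By Harris and (F1), requiring a wall in addition to (N3) costs at most a constant factor.

Let $\mathcal W$ be the event that $\gamma\in\mathcal Y$, the origin is hit, (P1), (P2), (N3) and $\mathcal O$ hold, and there is a wall. We have shown that
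$$\mathbf P[\mathcal W]\ge c\,\mathbf P[\gamma\in\mathcal Y,\ \text{hit and nice}]-Ce^{-cm}.\tag{4.2}$$

On $\mathcal W$, let $z_-$ and $z_+$ be the first and last sites of $\gamma$ on a wall. The wall surrounds $y_-$, so $z_-$ precedes $y_-$ and lies in one of the two small balls. It cannot lie in the ball around $y_+$: this would contradict (P2), since $\gamma[y_-,y_+]$ contains a high site by (N3). Thus $z_-\in B_{\rho r}(y_-)$, and $\gamma[z_-,y_-]$ is low. Likewise $z_+\in B_{\rho r}(y_+)$, and $\gamma[y_+,z_+]$ is low.

**Step 3: the surgery.** Divide $\partial B_{4r}$ into $O(1/\rho)$ arcs of diameter at most $\rho r/100$. At constant cost, restrict $\mathcal W$ to the most likely pair of arcs containing $y_\pm$.

Choose a pair of tubes for $\tau$ inside $V$, of width at least $\rho r/100$, ending in balls of radius $\rho r/4$ around the midpoints of these arcs. This is possible by (P1) and our choice of $\epsilon$. Now perform three operations.

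1. Replace the labels in $B_r$ by an independent sample. With probability $\mathbf P[F_\tau\in\mathcal H]$, this sample satisfies $F_\tau\in\mathcal H$. Assume that it does.
2. Raise labels in $B_{2r}\setminus B_{3r/5}$ so that this ring contains no low path of diameter $\epsilon r$. Channels survive, by Lemma 2.1. Together with (C3) and (N3), this gives (S) for each of them.
3. Lower labels in the tubes so that $T_\pm$ contains a low circuit around $\tau_\pm$, a low circuit around the arc of $y_\pm$, and a low path joining the two.

By (F1), the last two operations have constant cost. All changes take place strictly inside the wall. For the new labels, $z_-$ and $z_+$ are joined by a low path.

**Step 4: the new path.** Let $\gamma'$ be the new optimal path from $u$ to $v$. By Step 2, it can touch the wall only at sites of $\gamma$. Let $\gamma_0$ be the competitor made of $\gamma[u,z_-]$, the low connection, and $\gamma[z_+,v]$.

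We claim that $\gamma'$ has the same high sites as $\gamma_0$. Suppose that it misses one, and let $k$ be the highest one missed. By symmetry, assume that $k$ precedes $z_-$.

Follow $\gamma'$ from $u$ until it reaches the wall or $v$. This initial part has its old labels, avoids $k$, and ends at a site of $\gamma$ after $k$. So it contains a bypass of $k$ relative to $\gamma$. By Lemma 2.1, it contains a site off $\gamma$ with label larger than $U_k$. That site is high, so it is not on $\gamma_0$. Then $\gamma_0$ is cheaper than $\gamma'$, a contradiction.

Hence $\gamma'$ contains all the high sites of $\gamma_0$. Being no more expensive than $\gamma_0$, it has no others. This proves the claim.

Let $g_-$ be the last high site of $\gamma[u,z_-]$, and $g_+$ the first high site of $\gamma[z_+,v]$. By (N3), $g_\pm$ lies within $3\epsilon r$ of $y_\pm$. Both lie on $\gamma'$, and by (M) the part of $\gamma'$ strictly between them is low. By (S), it meets both tubes. Lemma 3.3 now gives $F_\tau\subseteq\gamma'$.

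It remains to show that $\gamma'\setminus B_{8r}\subseteq\gamma$. Otherwise, some excursion of $\gamma'$ away from $\gamma$ leaves $B_{8r}$. The excursion is low, by the claim. By (N3), it therefore stays outside $B_{7r}$ and has its old labels.

By Lemma 2.1, the part of $\gamma$ strictly between the ends of the excursion was low as well. So it stays outside $B_{6r}$ and also has its old labels. It is cheaper than the excursion, which contradicts the optimality of $\gamma'$.

Thus $\mathcal I_z$ holds after the surgery, and $\mathbf P[\mathcal I_z]\ge c\,\mathbf P[F_\tau\in\mathcal H]\,\mathbf P[\mathcal W]$. Sum over $z$, and use (4.1) and (4.2). ∎

### 4.3 Quasi-multiplicativity

Take for $\mathcal H$ the sets meeting $B_s$, and for $\mathcal Y$ all paths. Then $\mathbf P[\mathcal I_z]\le e(s,n/9)$. Under the hypotheses of Proposition 3.2, and for large $m$, we obtain
$$e(s,n/9)\ \ge\ c\,e(s,2r)\,m^{-2}\,\mathbf E X\ \ge\ c'\,e(s,2r)/m,\tag{4.3}$$
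with constants depending only on $D$.

**Lemma 4.2.** *There is an absolute $D_0$ such that every radius is $D_0$-regular for every $s$.*

**Proof.** We may assume $R\ge\bar s$. Let $t^*$ maximize $e(s,t)t^{3/2}$ over $1\le t\le R$. Then $t^*$ is $1$-regular.

If $t^*\le\max(32s,2r_0)$, the maximum is at most $C\bar s^{3/2}$. By (2.2), this is at most $C'e(s,R)R^{3/2}$.

Otherwise, (4.3) with $D=1$ gives $e(s,Mt^*)\ge c\,e(s,t^*)/M$ for all large $M$. Fix such an $M$ with $cM^{1/2}>1$. Maximality forces $Mt^*>R$. Hence $e(s,R)\ge c\,e(s,t^*)/M$, which again gives the claim. ∎

From now on, all parameters are chosen for $D=D_0$. Lemma 4.2 and (2.2) imply
$$e(s,2R)\asymp e(s,R),\qquad e(t,n)\le C(t/\bar s)^2e(s,n)\quad(t\ge\bar s).\tag{4.4}$$

**Lemma 4.3.** *For large $n$, $n/8\le|z|\le7n/8$ and $s\le n$, we have $\mathbf P[\pi_n\cap B_s(z)\ne\emptyset]\asymp e(s,n)$.*

**Proof.** The upper bound follows from (4.4). For the lower bound, set $r=n/32$. By monotonicity and (4.4), we may assume $s\le r/16$.

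By Proposition 3.2, with probability at least $c\,e(s,n)$ there is a channel of some fixed type, centered at $z$, through a site of $B_s(z)$. Choose tubes leading from it to $B_r(0)$ and $B_r(n)$ and containing these balls. This is possible when $\epsilon$ is small in terms of $\delta$, as we may assume.

Raise labels in $B_{4n}(z)\setminus B_{3r/5}(z)$ to obtain (S). Then lower labels in the tubes so that the channel is joined by low paths to low circuits around $0$ and $n$. Both operations have constant cost.

The new optimal path meets both circuits, and by (M) it is low in between. Lemma 3.3 shows that it meets $B_s(z)$. ∎

**Lemma 4.4.** *We have $b(r,n)\le C\,e(r,n)$.*

**Proof.** By (2.2), (4.4) and monotonicity, we may assume that $r$ is large and $r\le n/8$. Choose $K_2$ so that a $p_{-K_2}$-open crossing of $B_{2r}\setminus B_r$ has probability at most $1/8$.

Suppose that $\mathcal B(r,n)$ occurs without such a crossing. The contracted optimal path then has a $p_{-K_2}$-closed site in this ring. Lower labels in $B_{3r}\setminus B_{2r}$ to create a $p_{-K_2}$-open circuit, and shortcut the path along it.

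The result is cheaper than the old contracted optimum, and hence cheaper than every competitor avoiding $B_{3r}$. So $\mathcal E(3r,n)$ holds after the surgery. Since $\mathcal B(2r,n)$ is independent of the labels in the ring,
$$b(r,n)\le C\,e(3r,n)+\tfrac18\,b(2r,n).$$
Iterate this, using $e(3\cdot2^jr,n)\le C4^je(r,n)$ from (4.4). ∎

**Proof of Theorem 1.3.** The upper bound on $e(s,n)$ follows from (2.3) and Lemma 4.4.

Lemma 4.3 gives $\mathbf EX\ge c\,m^2e(r,n)$. So (4.3) gives the lower bound when $r/\bar s$ and $n/r$ are large. The remaining cases follow from (4.4).

By Proposition A.1, $\pi_n/n$ converges in law in the Hausdorff metric. Let $z$ be the midpoint between $0$ and $n=mr$. The portmanteau theorem gives
$$\limsup_{r\to\infty}\mathbf P[\pi_n\cap B_r(z)\ne\emptyset]\le\liminf_{r\to\infty}\mathbf P[\pi_n\cap B_{2r}(z)\ne\emptyset].$$
By Lemma 4.3 and (4.4), all limit points of $e(r,mr)$ are therefore comparable to $\varphi(m):=\limsup_re(r,mr)$, uniformly in $m$.

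Quasi-multiplicativity yields $\varphi(mm')\asymp\varphi(m)\varphi(m')$. Applying Fekete's lemma in both directions gives $\varphi(m)\asymp m^{-\xi}$ for some $\xi$. By (2.2), $\xi\in[0,1]$. Set $d=2-\xi$. ∎

## 5 Length and dimension

### 5.1 Moment bounds and a pattern lemma

Let $Y$ be a maximal $\bar s$-separated subset of $B_{r/16}$, where $s\le r/16$. Let $Y_\tau$ be the set of $y\in Y$ such that $F_\tau$ meets $B_s(y)$. Put $\mu=(r/\bar s)^2e(s,r)$. By Proposition 3.2, some type satisfies $\mathbf E|Y_\tau|\ge c\mu$.

Suppose that $y,y'\in Y_\tau$ are at distance $t\ge10\bar s$. Then translates of $\mathcal E(s,t/3)$ occur at both points, and a translate of $\mathcal B(2t,r/4)$ occurs at $y$. These three events are independent. By Theorem 1.3 and Lemma 4.4,
$$\mathbf P[y,y'\in Y_\tau]\le C\,\frac{e(s,r)^2}{e(t,r)}.\tag{5.1}$$
For closer pairs, the same bound holds with $t=\bar s$.

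Since $e(t,r)\ge ct/r$, summing gives $\mathbf E|Y_\tau|^2\le C\mu^2$. The Paley–Zygmund inequality then gives
$$\mathbf P[|Y_\tau|\ge c\mu]\ge c.\tag{5.2}$$

**Lemma 5.1.** *Let $\Phi$ be an increasing, translation-invariant function of finite sets, with $\Phi(\emptyset)=0$, and let $\kappa>0$. If $\mathbf P[\Phi(F_\tau)\ge\kappa]\ge\theta$ at scale $r=n/m$, with $r$ and $m$ large, then*
$$\mathbf P[\Phi(\pi_n)<\kappa]\le\frac{C}{\theta m}.$$

**Proof.** Apply Proposition 4.1 with $\mathcal H=\{\Phi\ge\kappa\}$ and $\mathcal Y=\{\Phi<\kappa\}$. If $|z-z'|>9r$, then $\mathcal I_z$ and $\mathcal I_{z'}$ are disjoint. Indeed, if both held, a path in $\mathcal Y$ would contain a translate of a set in $\mathcal H$. Hence $\sum_z\mathbf P[\mathcal I_z]\le C$. Now use $X\ge cm$. ∎

### 5.2 The growth exponent

**Proof of Theorem 1.1.** Fix $m$. By Theorem 1.3, for all large $r$,
$$C^{-1}m^{-\xi}\le\frac{e(0,mr)}{e(0,r)}\le Cm^{-\xi},$$
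with $C$ independent of $m$. Iterating, and then letting $m\to\infty$, gives $e(0,n)=n^{-\xi+o(1)}$. Thus $L(n)=n^{d+o(1)}$.

A site at distance $t$ from $\{0,n\}$ lies on $\pi_n$ with probability at most $e(0,t)$. By Lemma 4.2,
$$\mathbf E|\pi_n\cap B_{An}|\le CA^2L(n)\qquad(A\ge1).$$
Since $\operatorname{diam}(\pi_n)/n$ is tight, this proves tightness from above.

For tightness from below, use (5.2) with $s=0$, and Lemma 5.1 with $\Phi$ equal to cardinality. We get
$$\mathbf P\big[|\pi_n|<cL(n/m)\big]\le C/m$$
for large $m$ and $n/m$. Finally, $L(n/m)\ge m^{-2}L(n)$ by monotonicity. ∎

### 5.3 The dimension of branches

**Proof of Theorem 1.2.** By invariance, take $u=0$ and $v=1$. Let $\Lambda$ be the common trace of the paths from $0$ to $1$, given by Proposition A.1.

Fix $a>0$. By Theorem 1.3, a ball of radius $h$ at distance at least $a$ from both ends meets $\Lambda$ with probability at most $C_ah^\xi$. A first moment covering argument gives $\dim\Lambda\le d$.

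For the lower bound, fix $0<\alpha<d$. For $h>0$ and a nonempty compact set $F$, define
$$\Phi_h(F)=\sup_\nu\Big(\iint\max(|y-y'|,h)^{-\alpha}\,d\nu(y)\,d\nu(y')\Big)^{-1},$$
where $\nu$ ranges over probability measures on $F$, and the graph distance is extended to a norm on the plane. This function is increasing, translation invariant, and continuous in the Hausdorff metric.

Fix a large $m$ and a small $h$. Set $r=n/m$ and $s=hn$, and let $n$ be large. By (5.1) and Theorem 1.3,
$$\mathbf E\sum_{y,y'\in Y_\tau}\max\Big(\frac{|y-y'|}n,h\Big)^{-\alpha}\le C\mu^2\sum_{\substack{t\text{ dyadic}\\ s\le t\le r}}\Big(\frac tr\Big)^{d}\Big(\frac tn\Big)^{-\alpha}\le C'\mu^2m^\alpha.$$

For each $y\in Y_\tau$, put mass $1/|Y_\tau|$ at a site of $F_\tau\cap B_s(y)$. By (5.2) and Markov's inequality, $\Phi_h(F_\tau/n)\ge cm^{-\alpha}$ with probability at least $\theta>0$. The constants $c$ and $\theta$ do not depend on $m$ or $h$.

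Apply Lemma 5.1 and let $n\to\infty$. We obtain
$$\mathbf P\big[\Phi_h(\Lambda)<cm^{-\alpha}\big]\le C/m.$$
These events increase as $h\downarrow0$. Outside their union, weak compactness gives a probability measure on $\Lambda$ with finite $\alpha$-energy. Letting $m\to\infty$ shows that $\dim\Lambda\ge\alpha$ almost surely. ∎

The estimates above lose constant factors at each gluing. An exact coupling, like the one in [GPS13], would be needed to answer the following.

**Question 5.2.** Does the counting measure on $\pi_n$, divided by $L(n)$, converge to a measure determined by $\Lambda$?

## A Appendix: Optimal paths follow the tree

We use this consequence of the main theorem of [GPS18b]. The collection of all paths of the Minimal Spanning Tree on $n^{-1}\mathbb T$ converges in law to the collection of paths of $\mathsf{MST}_\infty$. The topology is the Hausdorff metric on compact sets of curves, with the uniform distance between curves on the sphere.

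The lattice tree can be built by adding sites in increasing order of their labels. Each new site is joined by one edge to every cluster adjacent to it. In particular, the tree restricted to any $p$-open cluster is connected.

**Proposition A.1.** *Almost surely, all paths of $\mathsf{MST}_\infty$ from $0$ to $1$ have the same trace $\Lambda$. Moreover, $\pi_n/n\to\Lambda$ in law in the Hausdorff metric.*

**Proof.** Fix a small $\epsilon>0$, and define levels at scale $r=n$. By (F1) and (F2), we can choose $A$, $K$, $\delta$ and $K'\ge K$, in this order, so that the following hold with probability at least $1-\epsilon$ for large $n$. Here low means $p_{-K}$-open.

- The path $\pi_n$ lies in $B_{An}$, and the low clusters meeting $B_{An}$ have diameter at most $\epsilon n$.
- Low circuits $\Gamma$ and $\Gamma'$ surround $B_{\delta n}(0)$ and $B_{\delta n}(n)$, respectively.
- A $p_{K'}$-open path joins these two balls.

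Let $\pi'$ be the part of $\pi_n$ from its last visit to $\Gamma$ to its next visit to $\Gamma'$. By (M), it is $p_{K'}$-open. Let $g_1,\dots,g_j$ be its high sites, in order.

Apply Lemma 2.2 to $\pi'$ at $g_i$. The two open clusters contain $\Gamma$ and $\Gamma'$, so $\mathcal A_{K'}(g_i,0,\delta n)$ occurs.

Fix a large $s_0$. Call a site $g$ **simple** if no other site of the $K'$-window lies in $B_{s_0}(g)$, and at most two low clusters adjacent to $g$ reach $\partial B_{s_0}(g)$. Three such clusters would produce six alternating arms. So a given site fails to be simple with probability at most $\alpha_6(s_0)+o(1)$ as $n\to\infty$, and we may detect this failure inside $B_{s_0}(g)\setminus\{g\}$.

By independence, (F3) and (F4), the expected number of non-simple sites among the $g_i$ is at most
$$Cn^2w\,\alpha_4(s_0,\delta n)\big(\alpha_6(s_0)+o(1)\big)\le C'\,\frac{\alpha_6(s_0)}{\alpha_4(s_0)}+o(1).$$
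Choosing $s_0$ large, we may assume that every $g_i$ is simple, at a further cost of $\epsilon$ in probability.

Then $\pi'$ runs through a chain $C_0,g_1,C_1,\dots,g_j,C_j$, where the $C_i$ are low clusters, $\Gamma\subseteq C_0$ and $\Gamma'\subseteq C_j$. By (M), the $C_i$ are distinct. Also, $C_{i-1}$ and $C_i$ are not yet connected when $g_i$ is added.

Every other neighbor of $g_i$ present at that time lies in a low cluster that does not reach $\partial B_{s_0}(g_i)$. By simplicity, that cluster has not grown since level $p_{-K}$. So the tree joins $g_i$ directly to both $C_{i-1}$ and $C_i$.

Every tree path from $B_{\delta n}(0)$ to $B_{\delta n}(n)$ meets $C_0$ and $C_j$. It therefore follows the whole chain, and leaves it only inside $\Gamma$ and $\Gamma'$. By (M), the same is true of $\pi_n$. Hence every such tree path is within Hausdorff distance $C\epsilon n$ of $\pi_n$.

Finally, couple the collections of tree paths so that they converge almost surely. By compactness, the limit contains a path from $0$ to $1$. Every such path is approximated by tree paths of the kind just considered. Since $\epsilon$ is arbitrary, its trace is the limit in probability of $\pi_n/n$. ∎
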